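\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\qed}{\hfill$\Box$\par\medskip}

\title{Wandering domains near an attracting line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We decide whether Sullivan's non-wandering theorem extends from an invariant
line of a holomorphic endomorphism of $\PP^k$ to the basin of that line.
For a superattracting line it does. In particular, a regular polynomial
endomorphism of $\CC^2$ has no wandering Fatou component escaping to infinity.
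For a line which is only attracting it does not: we construct a counterexample
of degree 11 in $\PP^2$. Earlier results on this question concern skew
products, and the example shows that the invariant fibration cannot be dropped
from all of them.
\end{abstract}

\begin{center}{\bf Notations}\end{center}

Distances and norms of derivatives refer to the Fubini--Study metric;

$\DD$ is the open unit disk in $\CC$;

$L$ is a projective line, and $B(x,r)\subset L$ is the {\em closed} disk
of radius $r$ about $x$;

$f:L\to L$ is a rational map of degree $d\ge2$, and $J$ is its Julia set;

$f_x^{-1}B$ is the component of $f^{-1}B$ containing $x$;

$\cC$ is the set of critical points of $f$ in $J$, and $d_c$ is the local
degree at $c$;

$\ell=\prod_{c\in\cC}d_c$ (so $\ell=1$ if $\cC=\emptyset$);

$\omega(p)$ is the set of accumulation points of the orbit of $p$.

\section{Statement of the results}

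Sullivan [S] proved in 1985 that every Fatou component of a rational map is
eventually periodic. In two variables this is false. Astorg, Buff, Dujardin,
Peters and Raissy [ABDPR] found an endomorphism of $\PP^2$ with a wandering
Fatou component, and Berger and Biebler [BB] found H\'enon maps with such
components. The domains of [ABDPR] converge to an invariant line which is
transversally parabolic. This leaves the question of what happens when the line
attracts its neighborhood. Does Sullivan's theorem, valid on the line, persist
in the basin?

The question has been studied for polynomial skew products
$(z,w)\mapsto(p(z),q(z,w))$. The answer is positive if the invariant fiber is
superattracting (Lilov [Li]), if the attraction is strong enough (Ji [J]), if
the map on the fiber is subhyperbolic (Peters and Smit [PS]), or if the skew
product is unicritical (Ji and Shen [JS]); see [Po] for a recent account.
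These works rely on the invariant family of vertical lines. As a first problem
beyond skew products, Dujardin [D] proposed the case of a superattracting
invariant line, which includes the line at infinity of a regular polynomial map.

We solve this problem, and we show that for attracting lines the answer is the
opposite one.

Let $F$ be a holomorphic endomorphism of $\PP^k$, $k\ge2$, of degree $d\ge2$.
Let $L$ be a line with $F(L)=L$, and put $f=F|L$. Choose coordinates $[Z:W:T]$
with $Z\in\CC^{k-1}$ and $L=\{Z=0\}$. Near $L$ define the {\em projection} and
the {\em height} by
\[
\pi[Z:W:T]=[0:W:T],\qquad h[Z:W:T]=\|Z\|/\|(W,T)\|.
\]
The line is {\em attracting with rate $\mu\in(0,1)$} if $h\circ F\le\mu h$ near
$L$. It is {\em superattracting} if $h\circ F=O(h^2)$. In $\PP^2$ the latter
just means that $L$ lies in the critical set of $F$. The {\em basin} of $L$
consists of the points whose orbits converge to $L$.

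\begin{Theorem}
Let $L$ be superattracting. Then every Fatou component of $F$ in the basin of
$L$ is eventually mapped to a Fatou component which meets $L$. In particular,
it is eventually periodic.
\end{Theorem}

A polynomial map of $\CC^2$ of degree $d\ge2$ is {\em regular} if it extends to
an endomorphism of $\PP^2$.

\head{Corollary 1.1.}{\em Every wandering Fatou component of a regular
polynomial endomorphism of $\CC^2$ has bounded orbit.}
\medskip

Now let $L$ be any attracting line. Call a Fatou component in its basin
{\em stray} if none of its forward images lies in a Fatou component meeting $L$.
Every wandering component in the basin is stray, and Theorem 1 says that a
superattracting line has no stray components. In general they obey the
following restrictions.

\begin{Theorem}
Let $L$ be attracting with rate $\mu$, and let $\Omega$ be a stray component.
Then

\noindent{\rm (i)} $\diam F^n(U)=O(\mu^{n/\ell})$ for every compact set
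$U\subset\Omega$;

\noindent{\rm (ii)} the set $\omega(p)$ is the same for all $p\in\Omega$, lies
in $J$, and contains a critical point of $f$.
\end{Theorem}

\head{Corollary 1.2.}{\em If $L$ is attracting and $J$ contains no critical
points of $f$, then the basin of $L$ contains no wandering Fatou component.}
\medskip

One preperiodic critical point in $J$ is enough to destroy this conclusion.

\begin{Theorem}
There are real analytic functions $\alpha(\lambda)$, $\beta(\lambda)$ with
$\alpha(0)=1$, $\beta(0)=-1$ such that the following holds for all small
$\lambda>0$. Let $P(w)=1+\alpha w+\beta w^2$ and
\begin{equation}\label{example}
F(z,w)=\Bigl(\lambda zP(w)+z^{11},\ \
\lambda^{-1}w(1-w)^{10}+zP(w)\bigl(1-(1-w)^4\bigr)\Bigr).
\end{equation}
Then $F$ is regular, the line $L=\{z=0\}$ is attracting in $\PP^2$ with rate
$O(\lambda)$, and the basin of $L$ contains a wandering Fatou component.
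\end{Theorem}

\head{Remark 1.1.} Here $f(w)=\lambda^{-1}w(1-w)^{10}$. The critical point $1$
is mapped to the repelling fixed point $0$, and the other finite critical point
$1/11$ escapes. So $f$ is subhyperbolic and has no neutral cycles. Thus the
theorem of [PS] does not extend beyond skew products. The construction uses
neither parabolic implosion nor thick horseshoes. It starts from the resonance
by which Peters and Vivas [PV] produced wandering {\em vertical disks} for skew
products. The new feature is that the transversal multiplier varies along $L$.
This allows us to trap an open set.
\medskip

The method behind Theorems 1 and 2 comes from Lyubich's work on interval maps
([L2], Proposition 2.2 and \S4, going back to [L1]). He pulls an interval back
along an orbit up to its first entry. Since the entry time is minimal, the
resulting chain contains a bounded number of turning points, unless some
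interval is periodic. Density can then be carried along the chain with bounded
loss. We apply this principle to chains of disks. A shortest chain violating
the estimate we want meets each critical point at most once. What we carry
along chains is the property that a projected holomorphic disk covers a given
disk of $L$. This property is stable under small errors, so no fibration is
needed. The general plan for Theorem 1, to compare upper and lower bounds for
disks in a wandering domain, is that of [Li] and [J].

The paper is arranged as follows. In \S2 we collect known facts and describe
the dynamics near the Fatou set of $f$. Chains of disks are estimated in \S3,
and coverings are transported along them in \S4. Section 5 is independent of
these and analyzes the map (\ref{example}). The theorems are proved in \S6.

\section{Preliminaries}

We use two results on rational maps, besides the classical theory in [M].

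\head{Theorem A} [S]. {\em Every Fatou component of $f$ is eventually
periodic.}

\head{Theorem B} [P]. {\em Every $f$-invariant probability measure $m$ on $J$
satisfies $\int\log\|Df\|\,dm\ge0$.}
\medskip

We also need two standard analytic facts.

\head{Bloch Lemma.}{\em There is $b>0$ such that every holomorphic map $u$ from
a neighborhood of $\overline\DD$ to $L$ with $Du(0)\ne0$ sends some subdomain of
$\DD$ conformally onto an open disk of radius $b\min(1,\|Du(0)\|)$.}
\medskip

This is the spherical form of Bloch's theorem. As usual, it follows by
rescaling at a point where $(1-|\zeta|)\|Du(\zeta)\|$ is maximal.

\head{\L ojasiewicz Lemma.}{\em There are $c_0>0$ and $\kappa_0\ge2$ such that,
for $p\in\PP^k$ and $r\le1$, the image under $F$ of the ball of radius $r$ about
$p$ contains the ball of radius $c_0r^{\kappa_0}$ about $Fp$.}
\medskip

Indeed, $F$ is finite and open, so $\dist(p,F^{-1}q)$ is continuous in $(p,q)$.
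In the chordal metric it is semialgebraic, and it vanishes wherever
$\dist(Fp,q)$ does. By the \L ojasiewicz inequality ([BCR], \S2.6) it is bounded
by a constant times a positive power of $\dist(Fp,q)$.

Until the end of \S4 the line $L$ is attracting with rate $\mu$. Fix a small
neighborhood $\{h<h_0\}$ and a constant $\Lambda\ge\max(2,\sup\|Df\|)$ such that
in this neighborhood
\begin{equation}\label{basic}
h(Fp)\le\mu h(p),\qquad \dist(\pi Fp,f\pi p)\le\Lambda h(p).
\end{equation}
For a tangent vector $v$ at $p$ put $|v|_\parallel=\|D\pi(v)\|$, and let
$|v|_\perp$ be the length of the orthogonal projection of $v$ to $\ker D\pi$.
At points of $L$ the differential $DF$ preserves $TL$ and has norm at most $\mu$
on the normal bundle. Hence, for $\Lambda$ large enough and $h=h(p)$,
\begin{equation}\label{cone}
\begin{split}
|DF(v)|_\parallel&\ge(\|Df(\pi p)\|-\Lambda h)\,|v|_\parallel-\Lambda|v|_\perp,\\
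|DF(v)|_\perp&\le\Lambda h\,|v|_\parallel+(\mu+\Lambda h)\,|v|_\perp .
\end{split}
\end{equation}
For a superattracting line (\ref{cone}) holds with $0$ in place of $\mu$.

Let $\cB$ be the union of the Fatou components of $F$ which meet $L$. It is open
and forward invariant. For skew products the next lemma is essentially the
``bulging'' theorem of [Li].

\head{Lemma 2.1.}{\em Let $y\in L\setminus J$ and $C>0$. For all large $n$ the
set $\{p:\pi p=f^ny,\ h(p)\le C\mu^n\}$ lies in $\cB$.}

\head{Proof.} This set is connected and meets $L$, so it suffices to show that
it lies in the Fatou set of $F$. By Theorem A, after passing to an iterate we
may assume that $y$ lies in a fixed Fatou component of $f$. The part of
$\{h<h_0\}$ over a proper compact subset of $L$ is bounded in an affine chart.
So by Montel's theorem an open set whose orbit stays there is in the Fatou set.

Suppose that $f^ny$ tends to an attracting fixed point. Take a small open disk
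$\Delta$ about it with $f(\Delta)\Subset\Delta$. By (\ref{basic}) the set
$\pi^{-1}\Delta\cap\{h<\theta\}$ is forward invariant for small $\theta$, and we
are done.

Suppose that $y$ lies in a rotation domain with linearizing coordinate $\chi$.
At the $n$-th step of the orbit of $p$ the function $|\chi\circ\pi|$ changes by
$O(\mu^nh(p))$, as long as the orbit stays over a given compact part of the
domain. So all orbits starting near the compact set
$\{|\chi|=|\chi(y)|\}\subset L$ stay over such a part, and we are done again.

In the parabolic case we may write $f(w)=w+aw^{q+1}+\dots$ with $a\ne0$. Put
$u=-1/(qaw^q)$ on the attracting sector which contains the tail of the orbit of
$y$, and extend $u$ by means of $\pi$. Consider
\[
\Pi=\{\operatorname{Re}u>A,\ h|u|^2<\theta\}
\]
with $A$ large and $\theta$ small. On this set (\ref{basic}) gives
\[
u\circ F=u+1+O(|u|^{-1/q})+O(h|u|^{1+1/q}).
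\]
So $|u\circ F-u-1|\le1/2$. Also $\mu(|u|+3/2)^2\le|u|^2$. Hence $\Pi$ is forward
invariant and lies in the Fatou set. Since $u(f^ny)/n\to1$, it contains the sets
in question for large $n$. \qed

The Fatou set of $F$ is completely invariant, and normality passes to the
restriction to $L$. So Lemma 2.1 gives $\cB\cap L=L\setminus J$. Each component
of $\cB$ therefore contains a Fatou component of $f$, and is eventually periodic
by Theorem A. This is why wandering components in the basin are stray.

Note also that a Fatou component which meets the basin is contained in it.
Indeed, by the identity theorem all limits of the iterates on it take values
in $L$.

\head{Lemma 2.2.}{\em {\rm (i)} For every open neighborhood $V\subset L$ of $J$
there is $\tau_0>0$ such that $\pi p\in V$ whenever $p\notin\cB$ and
$h(p)\le\tau_0$.

{\rm (ii)} On a stray component every limit of the iterates is a constant
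belonging to $J$.}

\head{Proof.} Part (i) holds because $\cB$ is a neighborhood of the compact set
$L\setminus V$. A limit map $H$ as in (ii) takes values in $L\setminus\cB=J$.
All the maps $f^j\circ H$ are limits of the iterates too, so they form a normal
family. If $H$ were not constant, it would have a holomorphic section over some
open disk contained in $J$. Then $\{f^j\}$ would be normal on this disk, which
is absurd. \qed

\section{An estimate for chains of disks}

This section concerns the rational map $f$ alone. Put $\delta(x)=\dist(x,\cC)$,
with $\delta\equiv\infty$ if $\cC$ is empty. Near $c\in\cC$ the map is
$t\mapsto t^{d_c}$ in suitable conformal charts. So we can fix $\rho_0>0$ and
$K\ge1$ such that the disks $B(c,4\rho_0)$ are disjoint, contain no other
critical points, and have the following properties. If $r\le\rho_0$,
$\delta=\dist(x,c)\le\rho_0$, and $s$ is below a fixed positive bound, then
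\begin{gather}
f(B(c,2r))\subset B(fc,Kr^{d_c}/2),\label{loc1}\\
\|Df\|\le K\delta^{d_c-1}\quad\mbox{on }B(x,\delta),\label{loc2}\\
f_x^{-1}B(fx,s)\subset
B\bigl(x,\,K\min(s/\delta^{d_c-1},\,s^{1/d_c})\bigr).\label{loc3}
\end{gather}
For $\delta=0$ the first term of the minimum is omitted.

Given $\eps>0$, choose three more constants in turn. First, let $T$ be a
positive integer with $K^{2|\cC|}\le e^{\eps T}$. Points of $\cC$ are not
periodic, so there is $\rho\in(0,\rho_0)$ with
\begin{equation}\label{rare}
f^i(B(c,\rho))\cap B(c,\rho)=\emptyset\qquad(c\in\cC,\ 1\le i\le T).
\end{equation}
Finally, take $\eta<\min(\rho,\frac14\diam J)$ and put
$V=\{x:\dist(x,J)<\eta/2\}$. We take $\eta$ so small that all critical points
within $2\eta$ of $J$ belong to $\cC$. We also require that, for $x\in V$ with
$\delta(x)\ge\rho$, the map $f$ be injective on $B(x,\eta)$ and that $\|Df\|$
differ there from $\|Df(x)\|$ by a factor of at most $e^\eps$.

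For $x\in V$ and $r\ge0$ put
\[
\Theta_x(r)=
\begin{cases}
e^\eps\|Df(x)\|\,r&\mbox{if }\delta(x)\ge\rho,\\
Kr\max(\delta(x),r)^{d_c-1}&\mbox{if }\dist(x,c)<\rho,\ c\in\cC.
\end{cases}
\]
A {\em chain} of length $n$ is a sequence of disks $B_j=B(x_j,r_j)$,
$0\le j\le n$, with $0<r_j\le\eta$, such that for each $j<n$ we have $x_j\in V$
and one of the following holds:

\smallskip\noindent
R. $B_j\cap\cC=\emptyset$, \ $x_{j+1}=fx_j$, \ and
$r_{j+1}\ge\Theta_{x_j}(r_j)$;

\noindent
C. $B_j$ contains a point $c\in\cC$, \ $r_{j+1}\ge Kr_j^{d_c}$, \ and
$\dist(x_{j+1},fc)\le r_{j+1}/2$.
\smallskip

We call the $j$-th step {\em regular} or {\em critical} accordingly. The centers
may jump at critical steps, and this will let us cut pieces out of a chain.
In both cases $f(B_j)\subset B_{j+1}$. At a critical step (\ref{loc1}) gives
more:
\begin{equation}\label{more}
B_j\subset B(c,2r_j),\qquad f(B(c,2r_j))\subset B_{j+1}.
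\end{equation}

\head{Lemma 3.1.}{\em Suppose that steps $i<j$ of a chain are critical with the
same point $c$. Then $B_0,\dots,B_i,B_{j+1},\dots,B_n$ is also a chain.}

\head{Proof.} If $r_j\le r_i$, then by (\ref{more})
\[
f^{j-i}(B(c,2r_i))\subset B_j\subset B(c,2r_i).
\]
By Montel's theorem this contradicts $c\in J$. So $r_i<r_j$, and the passage
from $B_i$ to $B_{j+1}$ satisfies condition C. \qed

\head{Lemma 3.2.}{\em There is $\gamma>0$ such that every chain satisfies
$r_n\ge\gamma r_0^\ell$.}

\head{Proof.} {\em Step 1.} We find $\gamma\in(0,\eta]$ such that
$r_n\ge\gamma$ whenever some $r_j$ equals $\eta$. We may assume $j<n$. Then
$B_j$ contains a disk of radius $\eta/2$ centered on $J$. By compactness there
is $N_0$ such that the image of any such disk under $f^m$, $m\ge N_0$, contains
$J$. As $\diam B_n<\diam J$, we get $n-j<N_0$. Every step satisfies
$r_{i+1}\ge{\rm const}\cdot r_i^d$, so the claim follows.

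{\em Step 2.} Suppose the lemma fails for this $\gamma$, and take a violating
chain of minimal length. Keeping its centers, consider all chains whose radii
are at least the given ones and whose ratio $r_n/r_0^\ell$ is at most the given
one. Their vectors of radii form a compact set. Indeed, condition C is closed,
and a limit of regular steps in which $B_j$ reaches $\cC$ is a critical step by
(\ref{loc1}). Choose a chain in this set with the largest $r_n$.

For this chain $r_n<\gamma$, so all $r_j<\eta$ by Step 1. By Lemma 3.1 and the
minimality of the length, each point of $\cC$ occurs in at most one critical
step. Let $\ell_j$ be the product of the numbers $d_c$ over the critical steps
$i<j$. Then $\ell_0=1$ and $\ell_n\le\ell$.

Now replace each $r_j$ by $t^{\ell_j}r_j$, with $t>1$ close to $1$. Regular
steps remain regular and critical steps remain critical. The ratio
$r_n/r_0^\ell$ is multiplied by $t^{\ell_n-\ell}\le1$, while $r_n$ increases.
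This contradicts our choice. \qed

We apply this to pull-backs in which an error is added at each step.

\head{Proposition 3.1.}{\em For every $\eps>0$ there are an open neighborhood
$V$ of $J$ and constants $C,S_0>0$ with the following property. Let $y_j=f^jy$
lie in $V$ for $0\le j<n$, and let $s_1,\dots,s_n\ge0$ satisfy
\[
S=\sum_{j=1}^ne^{3\eps j}s_j^{1/\ell}\le S_0 .
\]
Then there are numbers $R_0,\dots,R_n\in[0,CS]$ with $R_n=0$ and}
\[
f_{y_j}^{-1}B(y_{j+1},R_{j+1}+s_{j+1})\subset B(y_j,R_j)\qquad(0\le j<n).
\]

\head{Proof.} Keep $V$ as above. Let $\phi_x$ be the inverse function of
$\Theta_x$. In the two cases of the definition it equals
\[
\frac{s}{e^\eps\|Df(x)\|}\qquad\mbox{and}\qquad
\min\Bigl(\frac{s}{K\delta(x)^{d_c-1}},\ (s/K)^{1/d_c}\Bigr).
\]
It is increasing and concave, and tends to $0$ as $s\to0$, uniformly in
$x\in V$. We claim that, for $s$ below a fixed bound and $0\le j<i\le n$,
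\begin{equation}\label{phi}
\phi_{y_j}\circ\dots\circ\phi_{y_{i-1}}(s)\le(s/\gamma)^{1/\ell}.
\end{equation}
Let $s>0$, put $r_i=s$ and $r_m=\phi_{y_m}(r_{m+1})$, and argue by induction on
$i-j$. The radii $r_{j+1},\dots,r_i$ are at most $(s/\gamma)^{1/\ell}$. If the
bound on $s$ is small, they and $r_j$ are therefore at most $\eta$. Then the
disks $B(y_m,r_m)$, $j\le m\le i$, form a chain; at critical steps use
(\ref{loc1}). Lemma 3.2 gives (\ref{phi}).

Put $\psi_x=\sigma_x\phi_x$, where $\sigma_x=e^{2\eps}$ if $\delta(x)\ge\rho$
and $\sigma_x=K^2$ otherwise. By (\ref{loc3}) and the choice of $\eta$,
\begin{equation}\label{psi}
f_x^{-1}B(fx,s)\subset B(x,\psi_x(s))
\end{equation}
for all $x\in V$ and all $s$ below a fixed bound. By (\ref{rare}), the product
of the $\sigma_x$ over $m$ consecutive points of an orbit is at most
\[
e^{2\eps m}K^{2|\cC|(1+m/T)}\le K^{2|\cC|}e^{3\eps m}.
\]

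Define $R_n=0$ and $R_j=\psi_{y_j}(R_{j+1}+s_{j+1})$. By concavity $\phi_x$ is
subadditive, and $\phi_x(\sigma s)\le\sigma\phi_x(s)$ for $\sigma\ge1$. So for
small $S_0$ we get from (\ref{phi})
\[
R_j\le\sum_{i>j}\psi_{y_j}\circ\dots\circ\psi_{y_{i-1}}(s_i)
\le K^{2|\cC|}\sum_{i>j}e^{3\eps(i-j)}(s_i/\gamma)^{1/\ell}\le CS .
\]
In particular all the numbers $R_{j+1}+s_{j+1}$ are small enough for
(\ref{psi}) to apply. \qed

\head{Remark 3.1.} Taking only $s_n$ nonzero, we get
$\diam E\le C_\eps e^{\eps n}(\diam f^nE)^{1/\ell}$ for every connected set $E$
meeting $J$. A H\"older bound with a fixed exponential factor is due to Denker,
Przytycki and Urba\'nski [DPU]. For unicritical polynomials, derivative
estimates with a loss $e^{\eps n}$ were obtained by Levin, Przytycki and Shen
[LPS], who also exploit the absence of invariant disks about a critical point.
Theorem 1 would tolerate a cruder bound. The factor $e^{\eps n}$ is needed to
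allow every $\mu<1$ in Theorem 2.

\section{Transportation of coverings}

All maps of $\overline\DD$ below are holomorphic in a neighborhood of it. We say
that $u:\overline\DD\to L$ {\em covers} $B(y,R)$, $R\ge0$, if there is $\zeta$
with $u(\zeta)=y$ such that the component of $u^{-1}B(y,R)\subset\overline\DD$
containing $\zeta$ does not meet $\partial\DD$.

\head{Lemma 4.1.}{\em Let $s>0$, and let $u,\tilde u:\overline\DD\to L$ satisfy
$\dist(\tilde u,f\circ u)\le s$. Assume that
\[
f_y^{-1}B(fy,\tilde R+3s)\subset B(y,R).
\]
If $u$ covers $B(y,R)$, then $\tilde u$ covers $B(fy,\tilde R)$.}

\head{Proof.} Take $\zeta$ from the definition, so that
$\dist(\tilde u(\zeta),fy)\le s$. Let $X$ be the component of
$\tilde u^{-1}B(fy,\tilde R+2s)$ containing $\zeta$. The set $u(X)$ is
connected, contains $y$, and is mapped by $f$ into $B(fy,\tilde R+3s)$. Hence
$u(X)\subset B(y,R)$, and so $X\subset\DD$. In particular $\tilde u$ is not
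constant.

Let $\tilde\zeta$ minimize $\dist(\tilde u,fy)$ on the compact set $X$. The
minimum is at most $s<\tilde R+2s$, so $\tilde\zeta$ is an interior point of
$X$. Since $\tilde u$ is open, $\tilde u(\tilde\zeta)=fy$. The component of
$\tilde u^{-1}B(fy,\tilde R)$ containing $\tilde\zeta$ lies in $X$, and hence in
$\DD$. \qed

\head{Lemma 4.2.}{\em There are $\tau_0,C>0$ with the following property. If
$\varphi$ maps $\overline\DD$ into a stray component and
$h\circ\varphi\le\tau\le\tau_0$, then}
\[
\|D(\pi\circ\varphi)(0)\|\le C\tau^{1/\ell}.
\]

\head{Proof.} Choose $\eps$ with $e^{3\eps}\mu^{1/\ell}<1$, and take $V$ from
Proposition 3.1. Put $u_n=\pi\circ F^n\circ\varphi$. If $\tau_0$ is small,
Lemma 2.2 and (\ref{basic}) give
\[
u_n(\overline\DD)\subset V,\qquad \diam u_n(\overline\DD)\to0,\qquad
\dist(u_{n+1},f\circ u_n)\le\Lambda\tau\mu^n .
\]
Put $s_j=3\Lambda\tau\mu^{j-1}$. By the choice of $\eps$, the sum $S$ in
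Proposition 3.1 is $O(\tau^{1/\ell})$ uniformly in $n$. So for small $\tau_0$
the proposition applies and gives $R_0\le r:=C_1\tau^{1/\ell}$, where $C_1$
depends only on $F$.

Suppose that the lemma fails for $\varphi$, with $C$ large and $\tau_0$ small.
By the Bloch Lemma, $u_0$ maps a subdomain of $\DD$ conformally onto an open
disk of radius $3r$. Let $B$ be the concentric disk of radius $r$. Then $u_0$
covers $B(y,R)$ for all $y\in B$ and $R\le r$. We claim that
\begin{equation}\label{inside}
f^n(B)\subset u_n(\DD)\qquad(n\ge0).
\end{equation}
This is clear for $n=0$. Assume it for all times before $n$, and let $y\in B$.
The points $y,\dots,f^{n-1}y$ lie in $V$, so Proposition 3.1 provides radii
$R_0,\dots,R_n$. The map $u_0$ covers $B(y,R_0)$. Applying Lemma 4.1 $n$ times,
we find that $u_n$ covers $B(f^ny,0)$. This proves (\ref{inside}).

It follows that $\diam f^n(B)\to0$, so the center $y$ of $B$ is not in $J$. By
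(\ref{inside}), the set $F^n\varphi(\DD)$ contains a point over $f^ny$ of height
at most $\tau\mu^n$. For large $n$ this point lies in $\cB$, by Lemma 2.1. This
is impossible for a stray component. \qed

\section{Passage near a resonant saddle}

In this section $F$ is the map (\ref{example}), so that
$f(w)=\lambda^{-1}w(1-w)^{10}$. Both axes are invariant, and the origin is a
saddle with multipliers $\lambda$ and $\lambda^{-1}$. Let $\Phi$ be the
Poincar\'e function of $f$ at $0$. It is entire, and
\[
\Phi(0)=0,\qquad\Phi'(0)=1,\qquad\Phi(\xi/\lambda)=f(\Phi(\xi)).
\]
Since $P(0)=1$, the following functions are entire too:
\[
A(\xi)=\prod_{j\ge1}P(\Phi(\lambda^j\xi)),\qquad
G(\xi)=\xi A(\xi)P(\Phi(\xi)).
\]
We will see that $G$ governs successive returns to the saddle. The parameters
are chosen to give it a superattracting fixed point which corresponds to the
critical point $w=1$.

\head{Lemma 5.1.}{\em There are real analytic functions $\alpha(\lambda)$,
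$\beta(\lambda)$ with $\alpha(0)=1$, $\beta(0)=-1$ such that for every small
$\lambda>0$ some $\xi_*\ne0$ satisfies}
\[
\Phi(\xi_*)=1,\qquad G(\xi_*)=\xi_*,\qquad G'(\xi_*)=0 .
\]

\head{Proof.} Let $\Gamma$ be the local inverse of $w(1-w)^{10}$ at $0$, and put
$g(w)=\Gamma(\lambda w)$. For small complex $\lambda$ and $|w|<2$, this function
is holomorphic in both variables and $|g(w)|\le2|\lambda w|$. For $\lambda\ne0$
it is the inverse branch of $f$ fixing $0$. The products
\[
\Psi(w)=w\prod_{j\ge1}(1-g^jw)^{-10},\qquad Y(w)=\prod_{j\ge0}P(g^jw)
\]
are holomorphic in $(\lambda,\alpha,\beta,w)$. At $\lambda=0$ they reduce to $w$
and $P(w)$. For $\lambda\ne0$ we have $\Psi=\lim\lambda^{-j}g^j$. Hence
$\Phi(\lambda^j\Psi(w))=g^jw$ for $j\ge0$, and $G\circ\Psi=\Psi Y$.

Put $\xi_*=\Psi(1)$. For small $\lambda$ both $\xi_*$ and $\Psi'(1)$ are close
to $1$. So it is enough to solve
\[
Y(1)=1,\qquad(\Psi Y)'(1)=0 .
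\]
At $\lambda=0$ these equations are $\alpha+\beta=0$ and $1+2\alpha+3\beta=0$.
This linear system is nondegenerate, with solution $(1,-1)$. The implicit
function theorem gives $\alpha(\lambda)$ and $\beta(\lambda)$, and they are real
for real $\lambda$. \qed

Fix such parameters, with $\lambda<1/4$. From now on constants may depend on
$\lambda$.

\head{Lemma 5.2.}{\em Let $\xi$ stay in a bounded set, and let
$E=|z|+\lambda^n$ be small. Then
\[
F^n(z,\lambda^n\xi)=\bigl(\lambda^nz\,(A(\xi)+O(E)),\ \Phi(\xi)+O(E)\bigr).
\]
The intermediate iterates stay in a bounded set, and their first coordinates
are $O(|z|)$. All bounds are uniform in $n$.}

\head{Proof.} Near the origin use the coordinate $v=\Phi^{-1}(w)$. Since the
axes are invariant, in a small bidisk $\{|z|,|v|\le r\}$ the map has the form
\[
(z,v)\mapsto\bigl(\lambda zP(\Phi(v))(1+O(z)),\ \lambda^{-1}v\,(1+O(z))\bigr),
\]
and it reduces $|z|$ at least by half. Fix $j_0$ with $2\lambda^{j_0}|\xi|<r$
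for all $\xi$ considered. The initial point has
$v_0=\lambda^n\xi(1+O(\lambda^n))$, and $\sum|z_j|\le2|z|$ while the orbit stays
in the bidisk. By induction it stays there for $j\le n-j_0$, and
\[
v_j=\lambda^{n-j}\xi\,(1+O(E)),\qquad
z_j=\lambda^jz\,(1+O(E))\prod_{i<j}P(\Phi(v_i)).
\]
Replacing $v_i$ by $\lambda^{n-i}\xi$ multiplies the $i$-th factor by
$1+O(E\lambda^{n-i})$, and so multiplies the whole product by $1+O(E)$.

For the last $j_0$ steps we use that, on bounded sets,
\[
F^{j_0}(z,w)=\Bigl(\lambda^{j_0}z\Bigl(\prod_{i<j_0}P(f^iw)+O(z)\Bigr),\
f^{j_0}w+O(z)\Bigr).
\]
Finally, $\prod_{j>n}P(\Phi(\lambda^j\xi))=1+O(\lambda^n)$. Together these
estimates give the lemma. \qed

For a constant $\theta\in(0,1)$ put $r_n=\theta\lambda^{n/3}$, and for large $n$
define open boxes
\[
U_n=\{(\lambda^{n+1}t\xi,\ \lambda^n\xi):\ |\xi-\xi_*|<r_n,\ |t-1|<r_n^2\}.
\]

\head{Lemma 5.3.}{\em If $\theta$ is small, then
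$F^{n+1}(U_n)\subset U_{2n+1}$ for all large $n$. Moreover, the sets $F^n(U_n)$
converge to the point $(0,1)$.}

\head{Proof.} We take $n$ so large, depending on $\theta$, that
$\lambda^n\le r_n^2$. The constants implied below then depend neither on
$\theta$ nor on $n$. Let $(z_j,w_j)$ be the orbit of a point of $U_n$. By
Lemma 5.2,
\[
z_n=\lambda^{2n+1}t\xi\,(A(\xi)+O(\lambda^n)),\qquad
w_n=\Phi(\xi)+O(\lambda^n)=1+O(r_n).
\]
This proves the second assertion. Put $q=z_nP(w_n)$. By Lemma 5.1,
\[
q=\lambda^{2n+1}t\,(G(\xi)+O(\lambda^n))=\lambda^{2n+1}(\xi_*+O(r_n^2)).
\]
In particular $|q|$ is comparable to $\lambda^{2n}$, and so $r_n^6=O(|q|)$.
One more application of (\ref{example}) gives
\begin{align*}
z_{n+1}&=\lambda q+z_n^{11}=\lambda q\,(1+O(r_n^4)),\\
w_{n+1}&=O(r_n^{10})+q\,(1+O(r_n^4))=q\,(1+O(r_n^4)).
\end{align*}
Hence $(z_{n+1},w_{n+1})=(\lambda^{2n+2}\tilde t\tilde\xi,\,
\lambda^{2n+1}\tilde\xi)$, where
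\[
\tilde\xi=\xi_*+O(r_n^2),\qquad\tilde t=1+O(r_n^4).
\]
On the other hand, $r_{2n+1}=\theta^{-1}\lambda^{1/3}r_n^2$. So for small
$\theta$ this point lies in $U_{2n+1}$. \qed

\section{Proof of the main results}

\head{Proof of Theorem 1.} Suppose that there is a stray component $\Omega$.
Replacing it by a forward image, we find a closed ball $U\subset\Omega$ so close
to $L$ that
\begin{equation}\label{height}
h\le\exp(-2^n)\quad\mbox{on }F^n(U),\qquad n\ge0 .
\end{equation}
Let $p$ be its center, and put $x_n=\pi F^np$. By Lemma 2.2,
$\dist(x_n,J)\to0$. Put $\kappa=\kappa_0+1$. Iterating the \L ojasiewicz Lemma,
we see that for large $N$ the set $F^N(U)$ contains the ball of radius
$\exp(-\kappa^N)$ about $F^Np$. Fix an integer $Q$ with $2^Q>\kappa$.

\smallskip
{\em Step 1.} There are arbitrarily large $N$ such that
\begin{equation}\label{window}
\|Df(x_m)\|\ge e^{-dN^2}\qquad(N\le m<QN).
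\end{equation}
We adapt the argument of [P], Lemma 1. Take a large $n$ and put
$M=Q^{|\cC|+1}n$. Suppose that $x_i$ and $x_j$, with $n\le i<j<M$, both lie in
$B(c,e^{-n^2})$ for some $c\in\cC$. By (\ref{basic}) and (\ref{height}),
\[
\dist(f^{j-i}c,c)\le C\Lambda^M\bigl(e^{-n^2}+\exp(-2^n)\bigr)\le e^{-n^2/2}.
\]
Put $r=2e^{-n^2/2}$. Since $c$ is critical, $f^{j-i}$ maps $B(c,r)$ into the
disk of radius $C\Lambda^Mr^2<r/2$ about $f^{j-i}c$. So it maps $B(c,r)$ into
itself, contrary to $c\in J$.

Thus $\delta(x_m)\le e^{-n^2}$ for at most $|\cC|$ moments $m\in[n,M)$. One of
the intervals $[Q^in,Q^{i+1}n)$, $0\le i\le|\cC|$, contains no such moment. Let
$N$ be its left endpoint. Near $J$ we have
$\|Df(x)\|\ge{\rm const}\cdot\min(1,\delta(x))^{d-1}$, and (\ref{window})
follows.

\smallskip
{\em Step 2.} For such a large $N$ put $\tau=\exp(-2^N)$ and $a=e^{-dN^2}$.
Note that $\sqrt\tau/a\to0$ as $N\to\infty$. Let $v$ be a tangent vector at
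$F^mp$, $N\le m<QN$, with $|v|_\perp\le\sqrt\tau\,|v|_\parallel$. By
(\ref{cone}) with $\mu=0$,
\[
|DF(v)|_\parallel\ge\frac a2|v|_\parallel,\qquad
|DF(v)|_\perp\le2\Lambda\tau|v|_\parallel\le\sqrt\tau\,|DF(v)|_\parallel .
\]
So this cone of vectors is preserved from time $N$ to time $QN$.

Take a holomorphic disk $\varphi_0:\overline\DD\to F^N(U)$ with
\[
\varphi_0(0)=F^Np,\qquad|\varphi_0'(0)|_\perp=0,\qquad
|\varphi_0'(0)|_\parallel\ge{\rm const}\cdot\exp(-\kappa^N).
\]
The disk $\varphi=F^{QN-N}\circ\varphi_0$ lies in $F^{QN}(U)$, hence in a stray
component. The cone estimate bounds the derivative of its projection from below,
and Lemma 4.2 with (\ref{height}) bounds it from above:
\[
{\rm const}\cdot\exp(-\kappa^N)\,(e^{-dN^2}/2)^{QN}
\le\|D(\pi\circ\varphi)(0)\|\le C\exp(-2^{QN}/\ell).
\]
Since $2^Q>\kappa$, this fails for large $N$. So there are no stray components.
As we saw in \S2, the components of $\cB$ are eventually periodic. \qed

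\head{Proof of Theorem 2.} (i) A compact subset of $\Omega$ enters $\{h<h_0\}$
in finite time, so the heights on its $n$-th image are $O(\mu^n)$. Apply
Lemma 4.2 to the images under $F^n$ of holomorphic disks of a fixed small size,
centered at any point of $U$ and pointing in any direction. We get
\begin{equation}\label{collapse}
\sup_U\|D(\pi\circ F^n)\|=O(\mu^{n/\ell}).
\end{equation}
Enlarging $U$ to a connected finite union of balls, we conclude that
$\diam\pi F^n(U)=O(\mu^{n/\ell})$. Together with the bound on heights this
gives (i).

(ii) By (i) and Lemma 2.2, the set $X=\omega(p)$ does not depend on $p$ and lies
in $J$. Choose $p\in\Omega$ which is not a critical point of any iterate of $F$.

Suppose that $X\cap\cC=\emptyset$. Then $\log\|Df\|$ is continuous on the
compact invariant set $X$. Its integral is non-negative for every invariant
probability measure, by Theorem B. Fix $\nu\in(\mu^{1/\ell},1)$. There is $m$
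such that $\|Df^m\|>\nu^m$ on $X$, since otherwise a limit of empirical measures
would have integral at most $\log\nu$.

Apply (\ref{cone}) to $F^m$, which has rate $\mu^m<\nu^m$. For a small
$\theta>0$ and all large $n$, the map $DF^m$ sends the cone
$|v|_\perp\le\theta|v|_\parallel$ at $F^np$ into the same cone at $F^{n+m}p$.
On this cone it multiplies $|v|_\parallel$ by at least $\nu^m$. Fix one such
$n$. As $DF^n(p)$ is invertible,
\[
\|D(\pi\circ F^{n+jm})(p)\|\ge{\rm const}\cdot\nu^{jm}\qquad(j\ge0).
\]
This contradicts (\ref{collapse}). \qed

\head{Proof of Theorem 3.} Take $\alpha$ and $\beta$ from Lemma 5.1. The
homogeneous part of $F$ of top degree is $(z^{11},\lambda^{-1}w^{11})$, so $F$
is regular. In the affine chart $h=|z|/\sqrt{1+|w|^2}$. Hence the norm of the
normal derivative at $(0,w)$ is
\[
\lambda|P(w)|\,\frac{\sqrt{1+|w|^2}}{\sqrt{1+|f(w)|^2}} .
\]
For $|w|\le2$ this is at most $C\lambda$, with $C$ independent of $\lambda$. The
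same holds for $|w|\ge2$, since there $|f(w)|\ge2^{-10}|w|^{11}$. By continuity
it holds at $w=\infty$. So $L$ is attracting with rate $2C\lambda$.

Fix a large $n_0$ and put $n_{i+1}=2n_i+1$. By Lemma 5.3 the orbit of $U_{n_0}$
passes successively through the boxes $U_{n_i}$. By Lemma 5.2 it is bounded in
$\CC^2$ and converges to $L$. By Montel's theorem each of the connected open
sets $U_{n_i}$ lies in a Fatou component in the basin of $L$.

Suppose that the component containing $U_{n_0}$ is eventually periodic. Then
some $U_{n_i}$ lies in a component $\Omega$ with $F^m(\Omega)\subset\Omega$,
$m\ge1$. By Lemma 5.3 there are times $m_j\to\infty$ such that
$F^{m_j}\to(0,1)$ on $U_{n_i}$. By normality and the identity theorem the same
is true on all of $\Omega$. For $p\in\Omega$ we then get
\[
(0,1)=\lim_jF^{m_j}(F^mp)=F^m(0,1)=(0,0),
\]
a contradiction. So the component containing $U_{n_0}$ wanders. \qed

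\head{Proof of Corollary 1.1.} Let $L=\{Z=0\}$ be the line at infinity. The
first homogeneous coordinate of $F$ is $Z^d$, so $L$ is superattracting. The
complement of its basin is a compact invariant subset of $\CC^2$. By Theorem 1,
every wandering component lies in this set. \qed

\head{Proof of Corollary 1.2.} By Theorem 2(ii) there are no stray
components. \qed

\begin{thebibliography}{ABDPR}

\bibitem[ABDPR]{ABDPR} M. Astorg, X. Buff, R. Dujardin, H. Peters, J. Raissy.
A two-dimensional polynomial mapping with a wandering Fatou component.
Ann. of Math. 184 (2016), 263--313.

\bibitem[BB]{BB} P. Berger, S. Biebler. Emergence of wandering stable
components. J. Amer. Math. Soc. 36 (2023), 397--482.

\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy. Real Algebraic Geometry.
Springer, 1998.

\bibitem[DPU]{DPU} M. Denker, F. Przytycki, M. Urba\'nski. On the transfer
operator for rational functions on the Riemann sphere. Ergodic Theory Dynam.
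Systems 16 (1996), 255--266.

\bibitem[D]{D} R. Dujardin. Geometric methods in holomorphic dynamics.
Proceedings of the International Congress of Mathematicians, 2022.

\bibitem[J]{J} Z. Ji. Non-wandering Fatou components for strongly attracting
polynomial skew products. J. Geom. Anal. 30 (2020); arXiv:1802.05972.

\bibitem[JS]{JS} Z. Ji, W. Shen. The wandering domain problem for attracting
polynomial skew products. arXiv:2209.01715.

\bibitem[LPS]{LPS} G. Levin, F. Przytycki, W. Shen. The Lyapunov exponent of
holomorphic maps. Invent. Math. 205 (2016), 363--382.

\bibitem[Li]{Li} K. Lilov. Fatou theory in two dimensions. Thesis, University
of Michigan, 2004.

\bibitem[L1]{L1} M. Lyubich. Non-existence of wandering intervals and structure
of topological attractors of one dimensional dynamical systems, 1. Ergodic
Theory Dynam. Systems 9 (1989), 737--749.

\bibitem[L2]{L2} M. Lyubich. Ergodic theory for smooth one dimensional
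dynamical systems. Preprint, 1991.

\bibitem[M]{M} J. Milnor. Dynamics in One Complex Variable, 3rd edition.
Princeton University Press, 2006.

\bibitem[PS]{PS} H. Peters, I. M. Smit. Fatou components of attracting
skew-products. J. Geom. Anal. 28 (2018); arXiv:1508.06605.

\bibitem[PV]{PV} H. Peters, L. R. Vivas. Polynomial skew-products with
wandering Fatou-disks. Math. Z. 283 (2016); arXiv:1405.1340.

\bibitem[Po]{Po} T. Potthink. Fatou components of attracting skew products:
from polynomial classification to transcendental complexity. arXiv:2610.16583.

\bibitem[P]{P} F. Przytycki. Lyapunov characteristic exponents are nonnegative.
Proc. Amer. Math. Soc. 119 (1993), 309--317.

\bibitem[S]{S} D. Sullivan. Quasiconformal homeomorphisms and dynamics I.
Solution of the Fatou--Julia problem on wandering domains. Ann. of Math. 122
(1985), 401--418.

\end{thebibliography}
\end{document}
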